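# K-polystability and constant scalar curvature Kähler metrics under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Székelyhidi proved that a K-polystable Fano manifold is Kähler–Einstein if the curvature is bounded along the Kähler–Ricci flow and the Mabuchi energy is bounded below. We extend this to every polarised manifold, assuming only a lower Ricci bound and a diameter bound along the corresponding flow. More generally, a K-polystable manifold has a constant scalar curvature Kähler metric if it has metrics with these two bounds whose scalar curvatures converge weakly to a constant. The analogous statement holds for extremal metrics.

## 1. Introduction

Let $(X,L)$ be a polarised manifold of dimension $n$. All Kähler metrics on $X$ lie in $2\pi c_1(L)$. We write $S=\operatorname{tr}_\omega\operatorname{Ric}(\omega)$, $\hat S$ for its average, $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$, and $M$ for the Mabuchi energy. Functions are integrated against $\omega^n$, and $\operatorname{av}f$ is the average of $f$. Test configurations are normal and ample, and "cscK" means constant scalar curvature Kähler.

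### Known results

The main theorem of [Sz1] states that a K-polystable Fano manifold is Kähler–Einstein, provided that $M$ is bounded below and the full curvature tensor is bounded along the Kähler–Ricci flow. The present situation is as follows.

* For $L=-K_X$, K-polystability alone suffices, by Chen–Donaldson–Sun [CDS] and Tian [Ti]. Chen–Sun–Wang [CSW] gave a proof by the flow.
* For general $L$, a cscK metric implies K-polystability [BDL2]. Existence is equivalent to coercivity of $M$ modulo automorphisms [CC, BDL2]. It is also equivalent to strengthened forms of K-stability, by Boucksom–Jonsson [BJ], Darvas–Zhang [DZ] and Trusiani [Tr].
* A recent preprint of J. Liu [Liu] gives a K-polystable fivefold with no cscK metric. So for general $L$, ordinary K-polystability has to be supplemented by another hypothesis.
* One sufficient hypothesis is that a sequence of metrics converges smoothly, modulo diffeomorphisms, to a cscK metric [Sz1, CS]. For surfaces, singular limits have been treated under Sobolev or non-collapsing bounds [ZZ, LWZ]. In particular, Li–Wang [LW] prove existence in the K-polystable classes of the "controlled cone" of a surface.

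We give a sufficient hypothesis that allows singular limits, in every dimension and for every polarisation.

### Results

Call a family of Kähler metrics on $X$ **tame** if there are constants $\Lambda,D$ such that each member satisfies
$$\operatorname{Ric}(\omega)\ge-\Lambda\omega,\qquad \operatorname{diam}(X,\omega)\le D.$$

We consider two flows of metrics $\omega(t)=\omega(0)+i\partial\bar\partial u_t$. The *Calabi flow* is $\dot u=S-\hat S$. The *pseudo-Calabi flow* [CZ] is $\dot u=-h$, where $\Delta h=S-\hat S$ and $\operatorname{av}h=0$. For $L=-K_X$ the latter is the normalised Kähler–Ricci flow.

**Theorem 1.** *Let $(X,L)$ be K-polystable. If the pseudo-Calabi flow or the Calabi flow has a tame solution on $[0,\infty)$, then $(X,L)$ admits a cscK metric. For the Calabi flow, tameness along one sequence of times $t_j\to\infty$ suffices.*

Along the Fano Kähler–Ricci flow the diameter bound is automatic, by Perelman [SeT]. So Theorem 1 contains the main theorem of [Sz1]. It allows any polarisation, replaces the curvature bound by a lower Ricci bound, and drops the hypothesis on $M$.

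No flow is actually needed. Put
$$\delta(\omega)=\sup\Big\{\Big|\int_X f\,(S-\hat S)\Big| : f\in C^\infty(X,\mathbb R),\ |f|\le1,\ |df|_\omega\le1\Big\}.$$
Note that $\delta(\omega)\le\|S-\hat S\|_{L^1}$.

**Theorem 2.** *For a K-polystable polarised manifold the following are equivalent.*

* *(a) There is a cscK metric.*
* *(b) There is a tame sequence $\omega_j$ with $\delta(\omega_j)\to0$.*
* *(c) The Mabuchi energy is bounded below and has a tame minimising sequence.*

On a K-semistable Fano manifold there are metrics with $\operatorname{Ric}\ge t\omega$ for every $t<1$ (see [BBJ]). They satisfy (b), by Myers' theorem and the bound $\operatorname{av}|S-n|\le 2n(1-t)$. Thus Theorem 2 also extends the existence theorem of [CDS, Ti]. Liu's example shows that the diameter bound cannot be removed from (b) or (c); see Section 7.

Both theorems follow from a degeneration theorem with no stability hypothesis. Let $T\subset\operatorname{Aut}(X,L)$ be a compact torus containing the circle of scalars. For a $T$-invariant metric, each $\xi\in\operatorname{Lie}T$ has a Hamiltonian $\theta_\xi$, normalised by the action on $L$. Scalars give the constant functions. Define $\delta_\xi$ like $\delta$, with $\theta_\xi$ in place of $\hat S$.

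**Theorem 3.** *Let $\omega_j$ be a tame sequence of $T$-invariant metrics with $\delta_\xi(\omega_j)\to0$. Then $(X,L)$ has a $T$-equivariant test configuration whose central fibre $(Z,L_Z)$ has the following properties.*

1. *$Z$ is a klt variety, homeomorphic to a subsequential Gromov–Hausdorff limit of $(X,\omega_j)$.*
2. *The metrics subconverge as currents to a current with bounded potentials on $Z$. On $Z_{\rm reg}$ it is a smooth Kähler metric with bounded Ricci curvature and $S=\theta_\xi$.*
3. *The centraliser of $T$ in $\operatorname{Aut}(Z,L_Z)$ is reductive.*
4. *The Donaldson–Futaki invariant relative to $T$ is zero. If $\theta_\xi$ is constant, the ordinary Donaldson–Futaki invariant is zero.*

*In particular, if $T$ is maximal and $(X,L)$ is K-polystable relative to $T$ in the sense of [Sz2], then $(X,L)$ admits an extremal metric.*

The overall strategy is that of [D1, CDS, Ti]: take an algebraic limit, prove reductivity and vanishing of the Futaki invariant, and apply a slice argument. The algebraic limit is supplied by Donaldson–Sun [DS] and Liu–Székelyhidi [LS]. Limits of cscK metrics with bounded Ricci curvature were considered, for another purpose, in [D2].

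In the Fano case, the regularity, reductivity and Futaki steps rest on the Kähler–Einstein equation and the Ding functional, which are unavailable here. The new work is the regularity theorem of Section 2 and the singular Calabi–Lichnerowicz–Matsushima and Futaki theorems of Sections 3–5.

## 2. The limit metric

In Sections 2–5 we assume the hypotheses of Theorem 3. We pass to subsequences freely. Constants $c,C>0$ do not depend on $j$.

### 2.1 Results that we quote

The volume $V=\int_X\omega_j^n$ is fixed. Tameness therefore gives uniform lower bounds for the volumes of balls of fixed radius. It also gives the $L^1$ mean value inequality for nonnegative subharmonic functions and the Cheng–Yau gradient estimate for positive harmonic functions [Li]. Moreover, for some $\kappa=\kappa(n)>1$,
$$\|f-\operatorname{av}f\|_{2\kappa}\le C\|df\|_2,\tag{2.1}$$
$$\|f-\operatorname{av}f\|_\infty+\|df\|_\infty\le C\|\Delta f\|_\infty.\tag{2.2}$$
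The first half of (2.2) follows from (2.1) by Moser iteration. The second follows from $f=P_1f-\int_0^1P_t\Delta f\,dt$ and the heat semigroup bound $\|dP_tg\|_\infty\le Ct^{-1/2}\|g\|_\infty$ for $t\le1$ [BGL, §4.7].

We use the main theorem of [LS], with its partial $C^0$ estimate, in the form in which it is proved there following [DS, §4].

**Theorem (Donaldson–Sun, Liu–Székelyhidi).** *For a tame sequence there is $k$ such that, along a subsequence, the following holds. The $L^2$-orthonormal bases $(s_a)$ of $H^0(X,L^k)$ satisfy $\sum|s_a|^2\ge c$ and $|s_a|+|\nabla s_a|\le C$. They define embeddings whose images $X_j\subset\mathbb P^N$ converge, as algebraic varieties, to a normal variety $Z$. The embeddings converge to a homeomorphism from the Gromov–Hausdorff limit onto $Z$.*

Since the limit cycle is normal and has multiplicity one, the convergence holds in the Hilbert scheme, by Hironaka's lemma [Ha, III.9.11–12].

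Choose the bases to consist of $T$-weight vectors, with the weights in a fixed order. Then $T$ acts diagonally on $\mathbb C^{N+1}$, independently of $j$. All the $X_j$ lie in one orbit of the centraliser $\Gamma$ of $T$ in $GL(N+1,\mathbb C)$.

Replace $(L,\omega_j)$ by $(L^k,k\omega_j)$ and rescale $\xi$ accordingly. With $\varphi_j=-\log\sum|s_a|^2$, we have on $X_j$
$$\omega_j=\omega_{FS}+i\partial\bar\partial\varphi_j,\qquad |\varphi_j|+|d\varphi_j|_{\omega_j}\le C,\qquad \omega_{FS}\le C\omega_j.\tag{2.3}$$
The homeomorphism statement gives:

**(E)** *If $x_j,y_j\in X_j$ converge to the same point of $\mathbb P^N$ along a subsequence, then $d_{\omega_j}(x_j,y_j)\to0$ along it.*

We may also assume that the coordinates form a basis of $H^0(Z,\mathcal O(1))$. Indeed, for $m$ large choose monomials of degree $m$ that form a basis of $H^0(Z,\mathcal O(m))$. They are weight vectors, and they form a basis of $H^0(X_j,\mathcal O(m))$ for large $j$. Re-embed using them and rescale again. The new Fubini–Study potential differs from $m$ times the old one by a function that is smooth near $Z$. Hence all the properties above persist.

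Property (E) has the following consequence.

**(AA)** *If $f_j\in C^\infty(X_j)$ and $|f_j|+|df_j|_{\omega_j}\le C$, then along a subsequence $\sup_{X_j}|f_j-f|\to0$ for some $f\in C^0(\mathbb P^N)$.*

Indeed, the graphs of $f_j$ subconverge in the Hausdorff sense. By (E) the limit is the graph of a continuous function on $Z$, which we extend to $\mathbb P^N$.

In particular, $\varphi_j$ converges to a continuous $T$-invariant function $\varphi$ on $Z$. Put
$$U=Z_{\rm reg},\qquad \omega=\omega_{FS}+i\partial\bar\partial\varphi .$$

A matrix $A$ defines the vector field $\tilde v_A=\sum(Az)^a\partial/\partial z^a$ on $\mathbb C^{N+1}$, and an induced field $v_A$ on $\mathbb P^N$. Put $\theta_A^0=\tilde v_A\log|z|^2$. We identify $\operatorname{Lie}T$ with a space of real diagonal matrices $\xi$, acting by $e^{it\xi}$. The Hamiltonian of $\xi$ for $\omega_j$ is then
$$\theta_j=\theta^0_\xi+v_\xi\varphi_j .$$
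Its extrema occur at zeros of $v_\xi$, so $|\theta_j|\le C$.

### 2.2 Regularity

**Proposition 4.** *The form $\omega$ is a smooth Kähler metric on $U$, of volume $V$, with the following properties.*

* **(P1)** *$\omega_{FS}\le C\omega$ and $|\varphi|+|d\varphi|_\omega\le C$.*
* **(P2)** *$S(\omega)=\theta_\xi:=\theta_\xi^0+v_\xi\varphi$, and $|\operatorname{Ric}(\omega)|\le C$.*
* **(P3)** *Inequality (2.1) holds for $f\in C_c^\infty(U)$.*
* **(P4)** *For each $g\in C^\infty_c(U)$ there is $f\in C^\infty(U)$, with $f$ and $|df|$ bounded, such that $\Delta f=g-\operatorname{av}g$.*

*Proof.* **Step 1: a small correction term.** The number $\int(S_j-\theta_j)\,\omega_j^n$ is independent of $j$ and tends to zero, so it vanishes. Solve
$$\Delta_ju_j=S_j-\theta_j,\qquad \Delta_ja_j=\theta_j-\hat S,\qquad \operatorname{av}u_j=\operatorname{av}a_j=0.$$
By (2.2), $|a_j|+|da_j|\le C$. Given a smooth $g$ with $|g|\le1$, solve $\Delta_jf=g-\operatorname{av}g$ with $\operatorname{av}f=0$. Then (2.2) gives
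$$\Big|\int u_jg\Big|=\Big|\int(S_j-\theta_j)f\Big|\le C\delta_\xi(\omega_j).$$
Hence
$$\|u_j\|_{L^1(\omega_j^n)}\to0.\tag{2.4}$$

**Step 2: the corrected volume density is Lipschitz.** Fix $p\in U$. By flatness, near $p$ the $X_j$ are graphs over a ball $B\subset\mathbb C^n$, converging smoothly to $Z$. We use these charts, with $p$ at the origin. Let $\omega_E$ be the Euclidean metric and $d\lambda=\omega_E^n$.

By (2.3), $\omega_j=i\partial\bar\partial\phi_j\ge c\,\omega_E$ on $B$, where $\phi_j\to\phi$ uniformly and $|d\phi_j|_{\omega_j}\le C$. Put $F_j=\log(\omega_j^n/d\lambda)$. Then $F_j\ge-C$ and $\Delta_jF_j=-S_j$. Define
$$w_j=F_j+u_j,\qquad H_j=w_j+a_j+\tfrac{\hat S}{n}\phi_j .$$
We have $\Delta_jw_j=-\theta_j$ and $\Delta_jH_j=0$.

Let $B_j(r)$ be the $\omega_j$-ball of radius $r$ about the origin. Since $\omega_j\ge c\,\omega_E$, there is a fixed $r>0$ with $B_j(4r)\Subset B$. By (E), there is a fixed Euclidean ball $B'$ about the origin with $B'\subset B_j(r)$ for large $j$.

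The negative part of $H_j$ is subharmonic and is at most $C+|u_j|$. By (2.4) and the mean value inequality, $H_j\ge-C$ on $B_j(3r)$. On the other hand,
$$\int_{B'}H_j\,d\lambda\le\int_{B'}e^{F_j}d\lambda+C\|u_j\|_{L^1(\omega_j^n)}+C\le C,$$
so $H_j\le C$ at some point of $B'$. The Cheng–Yau estimate now bounds $H_j$ and $|dH_j|_{\omega_j}$ on $B_j(2r)$. The same bounds follow for $w_j$. By (E), $w_j$ subconverges uniformly on $B'$ to a continuous function $F$.

**Step 3: the limiting equations.** On $B'$ we have $u_j=w_j-F_j\le C$. Therefore
$$|e^{F_j}-e^{w_j}|=e^{F_j}|1-e^{u_j}|\le Ce^{F_j}|u_j|.$$
By (2.4), $e^{F_j}\to e^F$ and $F_j\to F$ in $L^1(B',d\lambda)$. Also $\theta_j\to\theta_\xi$ as distributions, and hence weak-$*$ in $L^\infty$. The powers of $\omega_j$ converge weakly, by Bedford–Taylor theory. We obtain, weakly on $B'$,
$$(i\partial\bar\partial\phi)^n=e^Fd\lambda,\qquad n\,i\partial\bar\partial F\wedge\omega^{n-1}=-\theta_\xi\,\omega^n.\tag{2.5}$$
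From $c\,\omega_E\le\omega_j\le Ce^{F_j}\omega_E$ we get $c\,\omega_E\le\omega\le C\omega_E$.

Gradient bounds also pass to the limit. Suppose that $f_j\to f$ uniformly and $i\partial f_j\wedge\bar\partial f_j\le C\omega_j$. Then $f_j$ is bounded in $W^{1,2}_{\rm loc}(d\lambda)$, and weak lower semicontinuity gives $i\partial f\wedge\bar\partial f\le C\omega$ with the same constant. This proves (P1), and shows that $F$ is Lipschitz.

**Step 4: smoothness.** By [W], a continuous plurisubharmonic function with bounded Laplacian and positive Hölder continuous Monge–Ampère density is locally $C^{2,\alpha}$ for some $\alpha>0$. So $\phi\in C^{2,\alpha}$.

The second equation in (2.5) is now a uniformly elliptic equation in divergence form, with $C^\alpha$ coefficients and bounded right side. Thus $F\in C^{1,\alpha}$, and the first equation gives $\phi\in C^{3,\alpha}$. Since $\theta_\xi$ involves only one derivative of $\phi$, iteration shows that $\phi$ is smooth. Then (2.5) says that $S(\omega)=\theta_\xi$.

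The functions $\Lambda\phi_j-F_j$ are plurisubharmonic, and so is their limit. Hence $\operatorname{Ric}(\omega)\ge-\Lambda\omega$ on $U$. Its trace $\theta_\xi$ is bounded on $U$, which proves (P2).

**Step 5: global properties.** On a resolution of $Z$, the current $\omega$ has bounded potentials. Its Monge–Ampère measure does not charge proper analytic sets, so $\int_U\omega^n=V$. Together with the local convergence, this shows that $\omega_j^n\to\omega^n$ weakly as measures on $\mathbb P^N$.

Extend functions in $C_c^\infty(U)$ smoothly to $\mathbb P^N$, so that they vanish near $Z\setminus U$. Passing to the limit in (2.1) gives (P3).

For (P4), solve $\Delta_jf_j=g-\operatorname{av}_jg$ with $\operatorname{av}_jf_j=0$. By (2.2) and (AA) there is a uniform limit $f$. It solves the equation weakly on $U$, so it is smooth. Its gradient is bounded by Step 3. ∎

## 3. The singularities of the limit

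Let $G\subset\Gamma$ be the stabiliser of $Z$, with Lie algebra $\mathfrak g$. Since $Z$ is embedded by a complete linear system, $G$ is the centraliser of $T$ in $\operatorname{Aut}(Z,\mathcal O(1))$.

On the affine cone over $Z$ put $r^2=|z|^2e^\varphi$. Let $K$ be the identity component of the subgroup of $G$ preserving $r$. It contains the image of $T$. It is compact, because $r$ is comparable to $|z|$ and the cone spans $\mathbb C^{N+1}$.

Replace the Hermitian form on $\mathbb C^{N+1}$ by a $K$-invariant one, keeping $r$ and $\omega$ fixed. This changes $\varphi$ by a smooth function on $\mathbb P^N$ and preserves (P1)–(P4).

Take a $G$-equivariant projective log resolution $\pi:Y\to Z$ that is an isomorphism over $U$. There is an effective divisor $E$ with support $Y\setminus U$ such that $-E$ is $\pi$-ample. Choose a $K$-invariant function $\tau=\log|s_E|^2\le0$ such that, for some $a>0$,
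$$\omega_Y=a\,\pi^*\omega_{FS}+i\partial\bar\partial\tau$$
extends from $U$ to a Kähler metric on $Y$. If $Z$ is smooth, take $\tau=0$.

Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
$$\chi_R=\chi(\tau/R)\in C_c^\infty(U),\qquad A_R=\{-2R\le\tau\le-R\},\qquad\hat\omega=\omega+\omega_Y .$$
The metric $\hat\omega$ has finite volume, since it has bounded potentials on $Y$. From now on, norms and integrals refer to $(U,\omega)$ unless stated otherwise.

**Lemma 5.** *As $R\to\infty$,*
$$\int\big(|d\chi_R|^2+|\Delta\chi_R|\big)=o(1/R),\qquad\int_U|d\chi_R|^2_{\hat\omega}\,\hat\omega^n=O(1/R).$$

*Proof.* The form $i\partial\bar\partial\tau$ on $U$ extends to a smooth form on $Y$ in the class $-2\pi c_1(E)$. Since $\omega$ has bounded potentials, $\Delta\tau$ is integrable. Moreover $\int\Delta\tau$ is a multiple of $E\cdot\pi^*\mathcal O(1)^{n-1}$. This number is zero, because normality gives $\dim\pi(E)\le n-2$.

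Choose a smooth nondecreasing $\gamma$, equal to $0$ on $(-\infty,-3]$ and to $1$ on $[-\frac12,\infty)$, with $\gamma'\ge\frac14$ on $[-2,-1]$. Integration by parts and dominated convergence give
$$\frac1{4R}\int_{A_R}|\partial\tau|^2\le\frac1R\int\gamma'(\tau/R)|\partial\tau|^2=-\int\gamma(\tau/R)\Delta\tau\longrightarrow-\int\Delta\tau=0 .$$
Also $\int_{A_R}|\Delta\tau|\to0$. The first estimate follows, since
$$\partial\chi_R=R^{-1}\chi'\,\partial\tau,\qquad \Delta\chi_R=R^{-1}\chi'\Delta\tau+R^{-2}\chi''|\partial\tau|^2.$$
For $\hat\omega$ we have $|\Delta_{\hat\omega}\tau|\le C$, and the same computation gives the second estimate. ∎

The rate $o(1/R)$ is what will allow us to integrate by parts against functions of size $O(1+|\tau|)$.

**Lemma 6.** *Put $F=\log(\omega^n/\omega_Y^n)$. Then $ce^{C\tau}\omega_Y\le\omega\le Ce^{-C\tau}\omega_Y$. In particular $|F|\le C(1+|\tau|)$.*

*Proof.* The Jacobian minors of $Y\to\mathbb P^N$ have common zeros only on $E$. By the Nullstellensatz, $\omega_{FS}\ge ce^{C\tau}\omega_Y$. With (P1) this gives the lower bound.

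For $m$ large, choose finitely many algebraic sections $\sigma_a$ of $K_U^{-1}\otimes\mathcal O(m)$ with no common zero on $U$. Measure them using $\omega^n$ and the Fubini–Study metric. By (P1) and the upper Ricci bound in (P2),
$$i\partial\bar\partial\log|\sigma_a|_\omega^2\ge-\operatorname{Ric}(\omega)-m\,\omega_{FS}\ge-C\omega .$$
So $\log|\sigma_a|^2_\omega+C\varphi$ is $C\omega_{FS}$-plurisubharmonic on $U$. On a normal space, plurisubharmonic functions extend across analytic sets of codimension at least two [GR]. Hence $|\sigma_a|_\omega^2=e^F|\sigma_a|^2_{\omega_Y}$ is bounded.

On $Y$, the $\sigma_a$ are rational sections whose poles and common zeros lie in $E$. Thus $\sum|\sigma_a|^2_{\omega_Y}\ge ce^{C\tau}$, and so $e^F\le Ce^{-C\tau}$. Together with the lower bound on the eigenvalues of $\omega$, this gives the upper bound. ∎

**Proposition 7.** *$Z$ is klt.*

*Proof.* Let $E_\alpha=\{s_\alpha=0\}$ be the components of $E$. Choose $b$ with $\pm\operatorname{Ric}(\omega)\le b\omega$. On $U$,
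$$0\le b\omega\mp\operatorname{Ric}(\omega)=b\,\omega_{FS}\mp\operatorname{Ric}(\omega_Y)+i\partial\bar\partial(b\varphi\pm F).\tag{3.1}$$
By Lemma 6, the functions $b\varphi\pm F+C\tau$ are bounded above. They therefore extend to quasi-plurisubharmonic functions on $Y$. By Siu's decomposition there are real numbers $a^\pm_\alpha$ such that
$$\eta_\pm=b\varphi\pm F-\sum a_\alpha^\pm\log|s_\alpha|^2$$
are quasi-plurisubharmonic, with generic Lelong number zero along each $E_\alpha$.

Adding the two functions shows that $a_\alpha^+=-a_\alpha^-=:a_\alpha$ and $\eta_++\eta_-=2b\varphi$. Each $\eta_\pm$ is bounded above, so both are bounded. Thus $F=\sum a_\alpha\log|s_\alpha|^2+O(1)$, and finiteness of the volume forces $a_\alpha>-1$.

By (3.1), both classes $b\,\pi^*\mathcal O(1)\pm(K_Y-\sum a_\alpha E_\alpha)$ contain positive currents with bounded potentials. They are therefore nef. Hence $K_Y\equiv\sum a_\alpha E_\alpha$ over $Z$.

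Choose rational numbers $d_\alpha$ with $\max(0,-a_\alpha)<d_\alpha<1$. By [BCHM], the minimal model program over $Z$ for the klt pair $(Y,\sum d_\alpha E_\alpha)$ yields a minimal model $Y'$. The pushforward of $\sum(a_\alpha+d_\alpha)E_\alpha$ to $Y'$ is effective, exceptional and nef over $Z$. By the negativity lemma it is zero.

So $Y'\to Z$ is small, $Y'$ is klt, and $K_{Y'}\equiv0$ over $Z$. By the relative basepoint-free theorem, a multiple of $K_{Y'}$ is pulled back from $Z$. Hence $Z$ is klt. ∎

## 4. Reductivity

Subscripts denote covariant derivatives in a unitary frame. For a complex function $f$, let $\mathcal Df=(f_{\bar k\bar l})$. Thus $\mathcal Df=0$ exactly when the vector field $\nabla^{1,0}f=f_{\bar k}\partial_k$ is holomorphic. Put
$$\mathcal H=\{\theta\in C^\infty(U,\mathbb C):\ \theta\text{ is }T\text{-invariant and }\mathcal D\theta=0\}.$$
No growth condition is imposed.

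**Lemma 8.** *The map $A\mapsto\theta_A:=\tilde v_A\log r^2=\theta_A^0+v_A\varphi$ is a complex linear isomorphism $\mathfrak g\to\mathcal H$, and $\nabla^{1,0}\theta_A=v_A$. It identifies $\operatorname{Lie}K$ with the purely imaginary elements of $\mathcal H$.*

*Proof.* In local coordinates $(x,\zeta)$ on the punctured cone over $U$, write $\log r^2=\log|\zeta|^2+\phi(x)$. A $\mathbb C^*$-invariant $(1,0)$-field $\tilde v$ that lifts $v$ and has $\tilde v\log r^2=\theta$ is given by
$$\tilde v=v+(\theta-v\phi)\,\zeta\partial_\zeta.$$
It is holomorphic exactly when $v$ is holomorphic and $v=\nabla^{1,0}\theta$. So the map is well defined and injective.

Given $\theta\in\mathcal H$, form this field $\tilde v$. Each $\tilde v(z^a)$ is a holomorphic section of $\mathcal O(1)$ on $U$. It extends to $Z$ by normality, so it is a linear form. Thus $\tilde v=\tilde v_A$ for a unique matrix $A$. By uniqueness $A$ commutes with $T$. Its flow preserves the cone, so $A\in\mathfrak g$.

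Finally, the derivative of $\log r^2$ along the real flow $e^{tA}$ is $2\operatorname{Re}\theta_A$. This gives the last assertion. ∎

If $f$ is bounded and locally Lipschitz with $df\in L^2$, then $\chi_Rf\to f$ in $W^{1,2}$ by Lemma 5. So (2.1) holds for all such $f$.

**Lemma 9.** *For $A\in\mathfrak g$, the functions $|v_A|$ and $\theta_A$ are bounded, and $\Delta\theta_A\in L^2$.*

*Proof.* Write $v=v_A$ and $u=\log(1+|v|^2)$. The Bochner formula is
$$\Delta|v|^2=|\nabla v|^2-\operatorname{Ric}(v,\bar v).\tag{4.1}$$
Together with $\big|\partial|v|^2\big|\le|v||\nabla v|$ and (P2), it gives $\Delta u\ge-C$. The field $v$ lifts to $Y$, so Lemma 6 gives $0\le u\le C(1+|\tau|)$.

For $0<a<b$, let $\psi(s)=\min\{(s-a)_+,b-a\}$ and $\Psi(s)=\int_0^s\psi$. Put $w=\psi(u)$. Then $\Delta\Psi(u)\ge|\partial w|^2-Cw$. Since $\Psi(u)=O(R)$ on $A_R$, Lemma 5 gives $\int\Psi(u)\Delta\chi_R\to0$. Hence
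$$\int|\partial w|^2\le C\int w,$$
with $C$ independent of $a$ and $b$.

Let $m(a)$ be the volume of $\{u>a\}$. It tends to zero as $a\to\infty$. We have
$$\|w\|_{2\kappa}\le C\|dw\|_2+C\|w\|_1,\qquad\|w\|_1\le m(a)^{1-\frac1{2\kappa}}\|w\|_{2\kappa}.$$
For large $a$ these inequalities give $\|w\|_{2\kappa}\le Cm(a)^{1-\frac1{2\kappa}}$. Therefore
$$m(b)\le C(b-a)^{-2\kappa}m(a)^{2\kappa-1}.$$
As $2\kappa-1>1$, the De Giorgi–Stampacchia iteration shows that $m(b)=0$ for large $b$. So $|v|$ is bounded. By (P1), so is $\theta_A$.

Integrating (4.1) against $\chi_R$ now gives $\nabla v\in L^2$. Finally, $\Delta\theta_A=\operatorname{div}v$. ∎

The next identity is the key point. It does not assume that $df$ is bounded.

**Lemma 10.** *If $f\in C^\infty(U,\mathbb C)$ is bounded and $\Delta f\in L^2$, then $df\in L^2$ and*
$$\int|\mathcal Df|^2=\int|\Delta f|^2-\mathcal R(f),\qquad\text{where }\ \mathcal R(f)=\int R_{k\bar l}\,f_{\bar k}\,(\bar f)_l .\tag{4.2}$$
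*If $f$ is also $T$-invariant, then $\mathcal R(f)=\mathcal R(\bar f)$.*

*Proof.* For real $f$, integrate $\Delta f$ and $\Delta(f^2)$ against $\chi_R$. In the limit we get $\int\Delta f=0$ and $\int|\partial f|^2=-\int f\Delta f$. With (2.1) this gives
$$\|df\|_2\le C\|\Delta f\|_2.\tag{4.3}$$
The same inequality follows for complex $f$.

We first prove (4.2) when $df$ is bounded and $d\Delta f$ has compact support. Apply the Riemannian Bochner formula to the real and imaginary parts of $f$, and integrate against $\chi_R$. This shows that $\nabla^2f\in L^2$. The Ricci identity gives
$$\big(f_{\bar k}(\bar f)_{kl}\big)_{\bar l}-\big(f_{\bar k}\Delta\bar f\big)_k=|\mathcal Df|^2-|\Delta f|^2+R_{k\bar l}f_{\bar k}(\bar f)_l .$$
The left side is the divergence of an $L^2$ vector field. Its integral against $\chi_R$ tends to zero, which proves (4.2) in this case.

For general $f$, choose $g_m\in C_c^\infty(U)$ converging to $\Delta f$ in $L^2$. Let $f_m$ be the solutions given by (P4). Then $\Delta f_m\to\Delta f$ in $L^2$, and $df_m\to df$ in $L^2$ by (4.3). The case already proved applies to $f_m$ and to $f_m-f_{m'}$. So $\mathcal Df_m$ is Cauchy in $L^2$. Its distributional limit is $\mathcal Df$, and (4.2) follows.

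For the last assertion, first let $f$ have compact support. Integration by parts and the contracted Bianchi identity give
$$\mathcal R(f)=-\int\bar f\,\big(R_{k\bar l}f_{l\bar k}+S_kf_{\bar k}\big),\qquad\mathcal R(\bar f)=-\int\bar f\,\big(R_{k\bar l}f_{l\bar k}+S_{\bar l}f_l\big).$$
Since $S=\theta_\xi$, the difference is $\int\bar f\,(v_\xi-\bar v_\xi)f$. This vanishes when $f$ is $T$-invariant. In general, apply this to the invariant functions $\chi_Rf$. They converge to $f$ in $W^{1,2}$, and $\mathcal R$ is continuous on $W^{1,2}$ by (P2). ∎

**Proposition 11.** *$G$ is reductive, and $K$ is a maximal compact subgroup of $G^0$.*

*Proof.* Let $\theta\in\mathcal H$. By Lemmas 8 and 9, Lemma 10 applies to both $\theta$ and $\bar\theta$. It gives $\|\mathcal D\bar\theta\|_2=\|\mathcal D\theta\|_2=0$. So $\mathcal H$ is closed under conjugation. By Lemma 8, $\mathfrak g=\operatorname{Lie}K\oplus i\operatorname{Lie}K$. Hence $G^0$ is the complexification of the compact group $K$. ∎

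## 5. The Futaki invariant

Let $T'\subset K$ be a torus containing the image of $T$. We regard $\operatorname{Lie}T'$ as a space of Hermitian matrices, acting by $e^{itA}$. For $A\in\operatorname{Lie}T'$, let $A_m$ be the action of $\tilde v_A$ on $H^0(Z,\mathcal O(m))$. Write
$$\operatorname{tr}A_m=b_0(A)m^{n+1}+b_1(A)m^n+O(m^{n-1}),$$
$$\operatorname{tr}(A_mB_m)=\langle A,B\rangle m^{n+2}+O(m^{n+1}).$$
Then $b_0(A)=\langle A,I\rangle$. Up to a nonzero normalising factor, the Donaldson–Futaki invariant is
$$\operatorname{DF}(A)=b_1(A)-\frac{b_1(I)}{b_0(I)}\,b_0(A).$$
The invariant relative to $T$ is $\operatorname{DF}(A^\perp)$, where $A^\perp$ is the component of $A$ orthogonal to $\operatorname{Lie}T$ [Sz2].

**Proposition 12.** *For all $A\in\operatorname{Lie}T'$ we have $2b_1(A)=\langle A,\xi\rangle$. Consequently $\operatorname{DF}(A^\perp)=0$. If $\xi$ is scalar, then $\operatorname{DF}(A)=0$.*

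*Proof.* Write $v=v_A$ and $v'=v_\xi$. Let $\rho=\operatorname{Ric}(\omega_Y)$, and let $q$ be the divergence of $v$ with respect to $\omega_Y^n$. Both are smooth on $Y$. For $s\in[0,1]$ put
$$\omega_s=\omega_{FS}+s\,i\partial\bar\partial\varphi,\qquad\theta_s=\theta_A^0+s\,v\varphi,\qquad\theta_s'=\theta_\xi^0+s\,v'\varphi,$$
$$\Xi_s=n\theta_s\,\rho\wedge\omega_s^{n-1}-q\,\omega_s^n-\theta_s\theta_s'\,\omega_s^n .$$

**Step 1: the value at $s=0$.** By normality, $H^0(Y,\pi^*\mathcal O(m))=H^0(Z,\mathcal O(m))$. For $p>0$, the sheaves $R^p\pi_*\mathcal O_Y$ are supported in dimension at most $n-2$. So the higher cohomology of $\pi^*\mathcal O(m)$ has dimension $O(m^{n-2})$, with weights $O(m)$. It does not affect $b_1$ or $\langle\cdot,\cdot\rangle$. Equivariant Riemann–Roch on $Y$ therefore gives
$$(2\pi)^nn!\,\big(2b_1(A)-\langle A,\xi\rangle\big)=\int_U\Xi_0 .$$

**Step 2: independence of $s$.** We have
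$$\iota_v\omega_s=i\bar\partial\theta_s,\qquad \iota_{v'}\omega_s=i\bar\partial\theta'_s,\qquad \iota_v\rho=-i\bar\partial q.$$
Define
$$\Theta_s=n(n-1)\theta_s\,\rho\wedge\omega_s^{n-2}-nq\,\omega_s^{n-1}-n\theta_s\theta'_s\,\omega_s^{n-1}.$$
Then
$$i\bar\partial\Theta_s=\iota_v\big(n\rho\wedge\omega_s^{n-1}-\theta'_s\omega_s^n\big)-\theta_s\,\iota_{v'}\omega_s^n .$$
For a top-degree form $\Omega$ we have $\partial\varphi\wedge\iota_v\Omega=(v\varphi)\Omega$. It follows that
$$\partial_s\Xi_s=i\partial\bar\partial\varphi\wedge\Theta_s+\partial\varphi\wedge i\bar\partial\Theta_s=-d\big(i\partial\varphi\wedge\Theta_s\big).$$
By (P1) and Lemma 9, the forms $\Xi_s$ and $\partial\varphi\wedge\Theta_s$ are bounded with respect to $\hat\omega$, uniformly in $s$. Hence, by Lemma 5,
$$\Big|\int_U\chi_R(\Xi_1-\Xi_0)\Big|\le C\int_U|d\chi_R|_{\hat\omega}\,\hat\omega^n\to0.$$
Thus $\int_U\Xi_0=\int_U\Xi_1$.

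**Step 3: the value at $s=1$.** Let $\theta=\theta_A$, which is real, and let $F$ be as in Lemma 6. Then $\rho=\operatorname{Ric}(\omega)+i\partial\bar\partial F$ and $q=\Delta\theta-vF$. Since $S=\theta_\xi$,
$$\Xi_1=(\theta\Delta F+vF-\Delta\theta)\,\omega^n=\big((\theta F_k)_{\bar k}-\Delta\theta\big)\,\omega^n .$$
Integrating by parts twice gives
$$\int_U\chi_R\,\Xi_1=\int(F-1)\,\theta\,\Delta\chi_R+\int F\,\bar v(\chi_R).$$
On $A_R$ we have $|F|\le CR$. So the first term tends to zero by Lemma 5.

The lift of $v$ to $Y$ is tangent to each component of $E$, so $v\tau$ is bounded. Hence $|\bar v(\chi_R)|\le C/R$. The second term is therefore at most $C\operatorname{Vol}(A_R)$ in absolute value, and it also tends to zero. This proves $2b_1(A)=\langle A,\xi\rangle$.

Since $I,\xi\in\operatorname{Lie}T$, we get $b_0(A^\perp)=b_1(A^\perp)=0$. If $\xi$ is scalar, then $b_1$ is a constant multiple of $b_0$, so $\operatorname{DF}=0$. ∎

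## 6. Proofs of the theorems

### Proof of Theorem 3

We use the Luna slice argument of [D1]. Embed the Hilbert scheme $\Gamma$-equivariantly in a projective space $\mathbb P(W)$, and let $[e]$ be the point of $Z$. By Proposition 11, the subspace $\mathbb Ce+\operatorname{Lie}\Gamma\cdot e$ has a $G$-invariant complement $W'$. The affine space
$$\mathcal N=\{[e+w]:w\in W'\}$$
is a linear representation of $G$ with origin $[e]$.

The map $\Gamma\times_G\mathcal N\to\mathbb P(W)$ is étale at $(1,[e])$, and hence on a $\Gamma$-invariant Zariski open set. Since $[X_j]\to[e]$, there are points $y_j\in\mathcal N\cap\Gamma\cdot[X_1]$ with $y_j\to[e]$.

An étale morphism of varieties has finite fibres. So the preimage of $\Gamma\cdot[X_1]$ in the étale locus consists of finitely many $\Gamma$-orbits. It follows that infinitely many $y_j$ lie in a single orbit $G^0\cdot y$, whose closure then contains the origin of $\mathcal N$.

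By the Hilbert–Mumford criterion there is a one-parameter subgroup $\lambda:\mathbb C^*\to G^0$ with $\lambda(t)y\to[e]$ as $t\to0$. After conjugating $\lambda$ and moving $y$ in its orbit, we may assume that $\lambda(S^1)\subset K$.

Pull back the universal family by the extension of $t\mapsto\lambda(t)y$ to $\mathbb C$. This is a $T$-equivariant test configuration for $(X,L)$ with scheme-theoretic central fibre $Z$. Its total space is normal because its fibres are.

Statements 1–4 now follow from Section 2.1 and Propositions 7, 4, 11 and 12, with $T'=T\cdot\lambda(S^1)$.

If $(X,L)$ is relatively K-polystable, the test configuration is a product. Then $(Z,\mathcal O(1))\cong(X,L)$, so $U=Z$. The metric $\omega$ is a smooth extremal metric on $X$. Undoing the rescaling of Section 2.1 puts it in the original class. ∎

### Proof of Theorem 2

If (a) holds, take the constant sequence. This gives (b). It also gives (c), because cscK metrics minimise $M$ [BB].

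**(b) ⇒ (a).** Apply Theorem 3 with $T$ the circle of scalars and $\theta_\xi=\hat S$. The test configuration has zero Donaldson–Futaki invariant, so it is a product. The limit metric is then a smooth cscK metric on $X$.

**(c) ⇒ (b).** Section 2.1 uses only tameness, so it applies to the minimising sequence $\omega_j$. The lower Ricci bound and the identity $\int S_j=\hat SV$ give $\int|\operatorname{Ric}(\omega_j)|\le C$.

Fix $f\in C^\infty(\mathbb P^N,\mathbb R)$. By (2.3), $|i\partial\bar\partial f|_{\omega_j}\le C_f$. So $\omega_{j,t}=\omega_j+t\,i\partial\bar\partial f$ is Kähler for $|t|\le t_0$, with $t_0$ independent of $j$. The Chen–Tian formula gives
$$\begin{aligned}M(\omega_{j,t})-M(\omega_j)={}&\int\log\frac{\omega_{j,t}^n}{\omega_j^n}\,\omega_{j,t}^n-t\sum_{p=0}^{n-1}\int f\operatorname{Ric}(\omega_j)\wedge\omega_{j,t}^p\wedge\omega_j^{n-1-p}\\&+\frac{t\hat S}{n+1}\sum_{p=0}^n\int f\,\omega_{j,t}^p\wedge\omega_j^{n-p}.\end{aligned}$$
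The first term is $O(t^2)$, because the volume ratio is $1+O(t)$ and has average one. With $\varepsilon_j=M(\omega_j)-\inf M$, we obtain
$$-\varepsilon_j\le-t\int f(S_j-\hat S)\,\omega_j^n+C_ft^2 .$$
Let $j\to\infty$, and then let $t\to0$ from both sides. This shows that $\int f(S_j-\hat S)\,\omega_j^n\to0$.

The measures $(S_j-\hat S)\omega_j^n$ have bounded total variation. So the same holds for every continuous $f$ on $\mathbb P^N$. Applying (AA) to functions that nearly attain $\delta(\omega_j)$, we conclude that $\delta(\omega_j)\to0$. ∎

This proof uses K-polystability only for test configurations with klt central fibre.

### Proof of Theorem 1

Put $e(t)=\|\partial h\|_2$ for the pseudo-Calabi flow, and $e(t)=\|S-\hat S\|_2$ for the Calabi flow. Normalise $u_0=0$ and $M(0)=0$. In both cases
$$\frac{d}{dt}M(u_t)=-e(t)^2,\qquad\delta(\omega(t))\le Ce(t),\qquad\|\dot u_t\|_1\le Ce(t).$$
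For the pseudo-Calabi flow the last inequality uses (2.1). For the Calabi flow none of the three statements uses tameness, and $e$ is nonincreasing. By Theorem 2, it suffices to show that $\inf_te(t)=0$.

If $M$ is bounded below, as assumed in [Sz1], this is immediate. In general we use the following consequence of Trusiani's theorem [Tr], stated in [TZ, Corollary 2.3]: *if $(X,L)$ is K-semistable, then $M$ has nonnegative asymptotic slope along every geodesic ray in the finite energy space $(\mathcal E^1,d_1)$ starting at $0$.*

Suppose that $e\ge c>0$. Then $M(u_t)\to-\infty$, and
$$M(u_t)\le-c'\int_0^t\|\dot u_s\|_1\,ds\le-c''d_1(0,u_t).$$
Since $M$ is bounded below on $d_1$-bounded sets, $d_1(0,u_t)\to\infty$.

We now extract a ray in the standard way (compare [BBJ, CC]). By convexity of $M$ [BB, BDL1], we have $M\le-c''s$ at distance $s$ along the geodesic from $0$ to $u_t$. The sets $\{d_1(0,\cdot)\le s,\ M\le0\}$ are compact, $M$ is lower semicontinuous, and limits of finite energy geodesics are finite energy geodesics [BBEGZ, BDL1]. So these segments subconverge to a geodesic ray of slope at most $-c''$. This contradicts K-semistability. ∎

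## 7. The diameter bound in Theorem 2 is needed

Liu's fivefold is a $\mathbb P^1$-bundle over a product of four curves. By [Liu, Theorem A], it is K-polystable and has no cscK metric. We use that theorem only in this section.

On this manifold Tian and Zhang [TZ, §3] consider the Calabi-ansatz metrics
$$\omega_\varepsilon=\sum_a\ell_a(x)\,\omega_a+dx\wedge\vartheta,\qquad x\in[0,1].$$
Here the $\ell_a$ are fixed positive affine functions, and $\operatorname{Ric}(\omega_a)=2\beta_a\omega_a$. The momentum profile is $F_\varepsilon/p$, where $p=\prod\ell_a$ and $F_\varepsilon=F_0+\varepsilon x^2(1-x)^2$ for a fixed polynomial $F_0$.

They show that $\|S(\omega_\varepsilon)-\hat S\|_\infty=O(\varepsilon)$, and that $M(\omega_\varepsilon)\to\inf M>-\infty$ [TZ, (3.21) and Proposition 3.2]. Their formula (2.18) gives
$$\operatorname{Ric}(\omega_\varepsilon)=\sum_a\Big(2\beta_a-\ell_a'\frac{F_\varepsilon'}p\Big)\omega_a-\Big(\frac{F_\varepsilon'}p\Big)'dx\wedge\vartheta .$$
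This is bounded with respect to $\omega_\varepsilon$, uniformly as $\varepsilon\to0$.

So without the diameter bound, both (b) ⇒ (a) and (c) ⇒ (a) fail. They fail even with a two-sided Ricci bound and uniform convergence of the scalar curvature. We do not know whether the lower Ricci bound can be removed.
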